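\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\ML}{\mathcal{ML}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ini}{in}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\theoremstyle{remark}
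\newtheorem*{remark}{Remark}

\begin{document}

\title{Zariski density of pseudo-Anosov orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Fix a closed oriented surface $S$ of genus $g\geq 2$. Lifting Fuchsian
representations to $\SL_2\C$ places the Teichm\"uller space $\T(S)$ inside
the character variety $\X_\C(S)$, which is irreducible of dimension $6g-6$.
Dumas and Kent \cite{DK} proved that Bers slices are Zariski dense in
$\X_\C(S)$. They did so by finding, in the Zariski closure, a set of Fuchsian
groups that accumulates on the whole Thurston boundary. We prove density for
sets that accumulate on as few as two points.

Call a pseudo-Anosov map \emph{reciprocal} if its stretch factor $k$ is
Galois conjugate to $1/k$. A \emph{subvariety of $\T(S)$} will mean an
irreducible component of the preimage of an algebraic subvariety of the
moduli space $\cM_g$. It is \emph{totally geodesic} if it has positive
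dimension and contains the Teichm\"uller disk through any two of its points.

\begin{bigthm}\label{thm:orbit}
Let $\varphi$ be a reciprocal pseudo-Anosov map whose axis lies in no proper
totally geodesic subvariety of $\T(S)$. Then the $\varphi$-orbit of every
point of $\T(S)$ is Zariski dense in $\X_\C(S)$.
\end{bigthm}

There must be exceptions, since the surfaces that cover an orbifold of a
given type form a totally geodesic subvariety on which trace relations hold.
But totally geodesic subvarieties are rare. Up to the mapping class group,
only finitely many have dimension greater than one \cite{Wright}. Those of
dimension at least three are covering constructions \cite{Jia}, and a
complete list is given in \cite{AJ}.

The second result is a transcendence theorem for the uniformization of
algebraic families of curves. Its closest classical relative is the
Ax--Lindemann theorem for the exponential function.

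\begin{bigthm}\label{thm:family}
Let $Z$ be a subvariety of $\T(S)$ whose image in $\cM_g$ is not compact.
Then $Z$ is Zariski dense in $\X_\C(S)$, unless a finite index subgroup of
its stabilizer preserves a proper totally geodesic subvariety.
\end{bigthm}

For example, the Teichm\"uller disk of the regular octagon is Zariski dense.
Both theorems come from a structure theorem for invariant subvarieties of
$\X_\C(S)$. Given $V\subset\X_\C(S)$, let $\Gamma_V$ be the group of mapping
classes that preserve both $V$ and our copy of $\T(S)$. (The second condition
defines a subgroup of finite index in $\Mod(S)$.) For a totally geodesic $N$,
let $QN$ be the set of nonzero quadratic differentials whose Teichm\"uller
disks lie in $N$.

\begin{bigthm}\label{thm:main}
Let $V\subset\X_\C(S)$ be an irreducible algebraic subvariety in which
$V\cap\T(S)$ is Zariski dense. Suppose that $\Gamma_V$ contains a reciprocal
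pseudo-Anosov map $\varphi$. Then the axis of $\varphi$ lies in a
$\Gamma_V$-invariant totally geodesic subvariety $N$ such that:
\begin{enumerate}
\item an earthquake path that starts at a smooth point of $V$, and is
directed by the horizontal foliation of an element of $QN$, stays in $V$;
\item $\dim_\C V\geq 2\dim_\C N$, so that $N$ is proper if $V$ is;
\item square-tiled surfaces are dense in $QN$.
\end{enumerate}
\end{bigthm}

Some hypothesis on $\varphi$ is needed here. A pseudo-Anosov map lifted from
a nonorientable surface preserves the fixed locus of the deck involution, and
no earthquake does so. We do not determine which totally geodesic
subvarieties actually arise. Also, we reach compact subvarieties of $\cM_g$
only when their monodromy contains a reciprocal element.

When $k$ has degree $6g-6$, the invariant foliations satisfy no rational
linear equation, and Theorem \ref{thm:orbit} follows from the dimension count
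in \cite{DK}. The difficulty lies in lower degrees, where the limit points of
an orbit carry too little information. Earlier work on orbit closures treats
small surfaces or large groups. Pseudo-Anosov dynamics on the cubic surfaces
associated with the punctured torus and the four-punctured sphere is studied
in \cite{Cantat}, the whole mapping class group in \cite{GT}, and the
monodromy of Lefschetz pencils in \cite{Banerjee}.

In outline, the argument runs as follows. The map $\varphi$ is linear in the
shear coordinates of each of its two laminations, and this forces $V$ to be
ruled by affine subspaces in both systems. We glue a half-plane from one
ruling to a half-plane from the other. The result is an entire curve in $V$,
which Liouville's theorem shows to be a Fenchel--Nielsen twist orbit. We then
study all the multicurves along which $V$ can be twisted. Taken in pairs,
they give a $\GL_2^+\R$-invariant set of quadratic differentials, and we show
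that its closure is $QN$ for a totally geodesic subvariety $N$.

\section{Shears and periods}

We identify measured foliations with measured laminations and write $\ML(S)$
for the space of either. A \emph{curve} is an essential simple closed curve.
The traces $\tr_\gamma$ of curves generate the coordinate ring of $\X_\C(S)$.
A \emph{multicurve} is a union of disjoint curves with positive rational
weights. Uniquely ergodic foliations are assumed to be minimal, so they have
intersection number zero only with their own multiples.

For $\lambda\in\ML(S)$, let $\ell_\lambda$ be the length function,
$E_{t\lambda}$ the earthquake flow, and $e_\lambda$ its vector field. Up to a
constant, $e_\lambda$ is the Weil--Petersson Hamiltonian field of
$\ell_\lambda$, and so
\begin{equation}\label{eqn:reciprocity}
e_\lambda\ell_\mu=-e_\mu\ell_\lambda .
\end{equation}
The field $e_\lambda$ is real analytic and depends continuously on $\lambda$.
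The map $\lambda\mapsto E_\lambda X$ is a homeomorphism $\ML(S)\to\T(S)$, and
$\ell_\gamma(E_{t\lambda}X)/t\to i(\gamma,\lambda)$ as $t\to\infty$
\cite{Kerckhoff,Wolpert}. We also allow real weights $u_i$ on disjoint curves
$\alpha_i$, in which case the last limit is $\sum|u_i|\,i(\gamma,\alpha_i)$.

Let $\hat\lambda$ be a maximal geodesic lamination, $\HH$ its space of real
transverse cocycles, and $\HH_\Z$ the integral lattice.

\begin{thm}[\cite{Thurston,Bonahon,Papadopoulos,Theret}]\label{thm:shear}
Shear coordinates identify $\T(S)$ with an open convex cone $\CC\subset\HH$,
and the horocyclic foliation gives a homogeneous homeomorphism $F$ from $\CC$
to an open subset of $\ML(S)$. Both maps are equivariant for mapping classes
that preserve $\hat\lambda$, and these act linearly on $\HH_\Z$. Moreover:
\begin{enumerate}
\item The identification extends to a local biholomorphism
$\rho:\CC+i\HH\to\X_\C(S)$, periodic under $4\pi i\HH_\Z$, with
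$|\tr_\gamma\rho(b)|\leq|\tr_\gamma\rho(\Re b)|$.
\item Put $I_\gamma(b)=i(\gamma,F(b))$. Then $\ell_\gamma$ is convex on
$\CC$, $\ell_\gamma\geq I_\gamma$, and $\ell_\gamma(tb)/t\to I_\gamma(b)$.
\item If $\lambda\in\ML(S)$ is supported in $\hat\lambda$, then
$\ell_\lambda(b)=i(\lambda,F(b))$ is linear in $b$. Up to sign, $e_\lambda$
is the constant field given by the transverse measure of $\lambda$.
\end{enumerate}
\end{thm}

The inequality in (1) holds because $\rho(b)$ is the holonomy of a pleated
surface with intrinsic metric $\Re b$. By (2), $I_\gamma$ is convex and
\begin{equation}\label{eqn:growth}
I_\gamma(b+v)\leq\ell_\gamma(b+v)\leq\ell_\gamma(b)+I_\gamma(v)
\qquad(b,v\in\CC).
\end{equation}
Convex functions are locally Lipschitz, so $\ell_\gamma-I_\gamma$ is bounded
near infinity in every closed cone contained in $\CC\cup\{0\}$.

Sending a nonzero quadratic differential to its vertical and horizontal
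foliations is a homeomorphism onto the open set of filling pairs in
$\ML(S)^2$ \cite{GM}. We denote the inverse by $q(\mu,\lambda)$. On any
differential, almost every direction is uniquely ergodic \cite{KMS}.

Given $q$, let $H$ be the anti-invariant part of the real first cohomology of
the orientation double cover, relative to the zeros. It has an integral
lattice and an intersection form $\omega$. The class $x+iy\in H+iH$ of
$\sqrt q$ is a local coordinate on the stratum. We call $q$ \emph{rational}
if $x$ and $y$ are rational. Equivalently, both foliations are multicurves.
These are the square-tiled surfaces, up to scale.

Let $\Pi$ be the plane spanned by $x$ and $y$. Each $w\in H$ in a conical
neighborhood of $\Pi\setminus\{0\}$ is the real part of the periods of a
differential near $\GL_2^+\R\cdot q$. The vertical foliation $F_w$ of this
differential depends only on $w$, and $w\mapsto F_w$ is locally injective.
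Thus $F_{-w}=F_w$ and $q=q(F_x,F_y)$.

Suppose that $\lambda=F_y$ has no saddle connections. The complement of the
lamination $\lambda$ consists of one ideal polygon for each zero, and we form
$\hat\lambda$ by adding diagonals. The shear of a transverse foliation is the
signed transverse measure between its singularities, which for $F_w$ is a
period of $w$ (see \cite[\S9]{Thurston} and \cite{Mirzakhani,CF}). So for
either half-plane of $\Pi\setminus\R y$ there is a rational linear injection
$j:H\to\HH$ with
\begin{equation}\label{eqn:j}
F(jw)=F_w\quad\text{for $w$ near this half-plane.}
\end{equation}
Up to sign, $jy$ is the transverse measure of $\lambda$.

\section{Initial forms}

Fix $\hat\lambda$ and a vector $v\in\CC$ with $F(v)$ uniquely ergodic. A
nonzero regular function $f$ on $\X_\C(S)$ has a Fourier expansion
$f\circ\rho=\sum c_\chi e^\chi$, where $\chi$ runs over $\frac12\HH_\Z^*$.
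The \emph{weight} of $e^\chi$ is $\chi(v)$.

\begin{lem}\label{lem:initial}
The nonzero terms have a largest weight $a$, which occurs finitely many
times. Let $\ini f$ be the sum of the terms of weight $a$. There is $c>0$
such that
$$\bigl|e^{-as}f(\rho(b+sv))-\ini f(b)\bigr|\leq e^{-cs}$$
whenever $s$ is large and $\|\Re b\|\leq cs$.
\end{lem}

\begin{proof}
Fix $b_0\in\CC$. By Theorem \ref{thm:shear}(1) and \eqref{eqn:growth}, there
is $K$ such that $|c_\chi|\leq Ke^{Kt-\chi(b_0+tv')}$ for all $t\geq0$ and
all $v'$ near $v$. Hence $|c_\chi|\leq Ke^{-\chi(b_0)}$, and $c_\chi\neq0$
implies $\chi(v)\leq K-\epsilon\|\chi\|$ for a fixed $\epsilon>0$. This
proves the first statement. It also shows that the other terms satisfy
$\chi(v)-a\leq-\epsilon'(1+\|\chi\|)$ for some $\epsilon'>0$. Summing them
gives the estimate.
\end{proof}

Write $\Psi_\gamma=\ini\tr_\gamma$. By \eqref{eqn:growth} its weight is
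$I_\gamma(v)/2$, it has no real zeros, and
$$ g_\gamma(b):=2\log|\Psi_\gamma(b)|
=\lim_{s\to\infty}\bigl(\ell_\gamma(b+sv)-sI_\gamma(v)\bigr)
\qquad(b\in\HH).$$
The limit is decreasing, and $g_\gamma$ is convex.

\begin{lem}\label{lem:coordinates}
\begin{enumerate}
\item Near any real point, some $6g-6$ of the functions $\Psi_\gamma$ are
local coordinates on $\HH+i\HH$.
\item Suppose that $X_s\in\T(S)$ satisfies
$\ell_\gamma(X_s)=sI_\gamma(v)+O_\gamma(1)$ for every curve $\gamma$ as
$s\to\infty$. Then the shear coordinates of $X_s$ are $sv+O(1)$.
\end{enumerate}
\end{lem}

\begin{proof}
We first show that if every $I_\gamma$ has nonnegative one-sided derivative
at $v$ in the direction $u$, then $u\in\R_{\geq0}v$. Fix $\epsilon>0$ with
$v+\epsilon u\in\CC$. Convexity gives $I_\gamma(v+\epsilon u)\geq
I_\gamma(v)$ for all $\gamma$. Letting weighted curves tend to
$F(v+\epsilon u)$, we find $i(F(v+\epsilon u),F(v))=0$. Unique ergodicity
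makes $u$ a multiple of $v$, and the multiple is nonnegative.

For (1), suppose that $dg_\gamma(u)=0$ at $b$ for all $\gamma$. Then
$g_\gamma(b+tu)\geq g_\gamma(b)$ for all real $t$, and so
$\ell_\gamma(b+s(v\pm\epsilon u))\geq sI_\gamma(v)+g_\gamma(b)$. Dividing by
$s$ gives $I_\gamma(v\pm\epsilon u)\geq I_\gamma(v)$ for all small
$\epsilon$. Thus both $u$ and $-u$ lie in $\R_{\geq0}v$, and $u=0$.

For (2), let $b_s$ be the coordinates of $X_s$. The foliations $F(b_s)/s$ are
bounded, and any limit $\mu$ satisfies $i(\gamma,\mu)\leq I_\gamma(v)$ for
all $\gamma$. So $\mu$ is a multiple of $F(v)$. Take $\lambda\neq0$ supported
in $\hat\lambda$. Since $X_s\to F(v)$ in Thurston's compactification, Theorem
\ref{thm:shear}(3) gives
$i(\lambda,\mu)=\lim\ell_\lambda(X_s)/s=i(\lambda,F(v))>0$. Therefore
$b_s/s\to v$, and it follows that $I_\gamma(b_s)=sI_\gamma(v)+O_\gamma(1)$.
If $b_s-sv$ were unbounded, then every $I_\gamma$ would have derivative zero
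at $v$ in a limiting direction $u\neq0$. This contradicts the first
paragraph.
\end{proof}

\section{Linearity}

From now on $V$ is as in Theorem \ref{thm:main}, and $m=\dim_\C V$. Let $O$
be the set of smooth points of $V$ that lie in $\T(S)$. It is a real analytic
manifold of dimension $m$, and each of its nonempty open subsets is Zariski
dense in $V$. We call a vector field \emph{tangent} if it is tangent to $O$
at every point of $O$. If $e_\lambda$ is tangent, then
$E_{t\lambda}(O)\subset V$ for all $t$, by analyticity.

In this section and the next, $\varphi$ is any reciprocal pseudo-Anosov
element of $\Gamma_V$. Let $q$ be its quadratic differential, and let
$W\subset H$ be the smallest rational subspace containing $\Pi$. Choose
$\hat\lambda$ and $j$ as in \eqref{eqn:j}.

\begin{thm}\label{thm:linear}
Let $b\in\CC$ and $w\in W$ satisfy $b+jw\in\CC$. If $\rho(b)\in V$, then
$\rho(b+jw)\in V$.
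\end{thm}

\begin{proof}
Replace $\varphi$ by a power, positive or negative, that preserves
$\hat\lambda$ and multiplies $F_x$ by $k>1$. Let $A$ be its action on $\HH$,
and put $v=jx$. For $b\in\CC$, the foliations $k^{-n}\varphi^nF(b)$ converge
to a positive multiple of $F_x$ \cite[Exp.~12]{FLP}. So $k$ is a simple
eigenvalue of $A$ that dominates all the others, and for some $1<\theta<k$ we
have
\begin{equation}\label{eqn:iterate}
A^nb=c(b)k^nv+O(\theta^n),\qquad c(b)>0.
\end{equation}
As $j$ is equivariant, $k$ is a simple eigenvalue on $H$, and by symmetry so
is $1/k$. Their eigenlines $\R x$ and $\R y$ are Galois conjugate. Hence $jW$
is the smallest rational subspace containing $v$.

In the ring of Laurent polynomials $\C[e^\chi]$, let $J$ be the ideal
generated by the initial forms of the functions that vanish on $V$. Take
finitely many initial forms that generate $J$, and multiply them by monomials
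so that they have weight zero. Let $\mathbf f$ be the resulting vector of
generators. It is invariant under translation by $v$, and therefore by $jW$.
The ideal $J$ is $A$-invariant because $V$ is $\varphi$-invariant, so
$\mathbf f\circ A^{-1}=B\mathbf f$ for a matrix $B$ of Laurent polynomials.
We may take the entries of $B$ to have weight zero. Then
$$\mathbf f(b)=B(Ab)\,B(A^2b)\cdots B(A^nb)\,\mathbf f(A^nb).$$
Let $b$ be any point of $\rho^{-1}(V)$, and apply \eqref{eqn:iterate} to
$\Re b$. The product of matrices has norm at most $\exp O(\theta^n)$. By
Lemma \ref{lem:initial}, $\|\mathbf f(A^nb)\|\leq\exp(-ck^n)$ for some $c>0$
and all large $n$. Thus $\mathbf f(b)=0$.

Now let $b$ be real. Choose a branch of $\rho^{-1}(V)$ at $b$, and an
irreducible component $Y$ of the algebraic set $\{\mathbf f=0\}$ that
contains it. Any $m+1$ traces satisfy a nonzero polynomial relation on $V$.
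The part of top weight of this relation, evaluated on the corresponding
$\Psi_\gamma$, is either zero or an initial form, so it lies in $J$.
Therefore any $m+1$ of the $\Psi_\gamma$ are algebraically dependent on $Y$,
and Lemma \ref{lem:coordinates}(1) gives $\dim Y\leq m$. So our branch is a
branch of $Y$. Since $Y$ is invariant under the connected group $jW$, we have
$\rho(b+tjw)\in V$ for small $t$, and then for $0\leq t\leq1$ by analyticity.
\end{proof}

\begin{remark}
The linear action of a pseudo-Anosov map in shear coordinates is well known;
see \cite[\S9]{BD}. The zero set of $J$ plays the role of an initial
degeneration of $V$ at a point of its logarithmic limit set.
\end{remark}

\section{Gluing}

Theorem \ref{thm:linear} holds equally for the shear coordinates of $F_x$.
Comparing the two systems produces twist flows.

\begin{thm}\label{thm:twist}
Let $\delta_0\in\Pi\setminus(\R x\cup\R y)$. If $\delta\in W$ is rational and
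sufficiently close to $\delta_0$, then $e_{F_\delta}$ is tangent.
\end{thm}

\begin{proof}
Changing signs, we may assume that $\delta_0$ is a positive combination of
$x$ and $-y$. Let $\rho$ and $j$ refer to $\lambda=F_y$ and the half-plane
containing $x$. Let $\rho'$ and $j'$ refer to $F_x$ and the half-plane
containing $y$. Choose a positive combination $\nu$ of $x$ and $y$ such that
$F_\nu$ is uniquely ergodic and $\nu$ lies in no proper rational subspace of
$W$. Almost every choice will do.

Write $F_\delta=\sum d_i\delta_i$. If $\delta$ is close to $\delta_0$, then
both $j\delta$ and $-j'\delta$ represent $F_\delta$. In addition, for $w$
near the segment $[\nu,y]$, the curves $\delta_i$ are cores of cylinders on
$q(F_w,F_\delta)$. So $w\mapsto i(\delta_i,F_w)$ agrees near this segment
with a rational linear form that is positive there. Rescale $\delta$ so that
$j\delta$ and $j'\delta$ are even integral cocycles. The maps
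$$P_{s,t}(b)=\rho\bigl(b+j(s\nu+t\delta)\bigr),\qquad
P'_{s,t}(b)=\rho'\bigl(b+j'(s\nu+t\delta)\bigr)$$
then have period $2\pi i$ in $t$. For bounded $b$ and large $s$, the first is
defined when $\Re t\geq-1$ and the second when $\Re t\leq1$.

\smallskip\noindent\emph{Step 1: the transition maps converge.}
Form $\Psi_\gamma$ and $\Psi'_\gamma$ with respect to $j\nu$ and $j'\nu$. By
the choice of $\nu$, all their exponents restrict to a single linear form
$a_\gamma$ on $W$. It is the unique rational form with
$2a_\gamma(\nu)=i(\gamma,F_\nu)$. Lemma \ref{lem:initial} gives
\begin{equation}\label{eqn:limit}
e^{-a_\gamma(s\nu+t\delta)}\tr_\gamma\circ P_{s,t}\to\Psi_\gamma,\qquad
e^{-a_\gamma(s\nu+t\delta)}\tr_\gamma\circ P'_{s,t}\to\Psi'_\gamma
\end{equation}
as $s\to\infty$. The convergence is locally uniform in $b$ and uniform for
$|\Re t|\leq1$.

Let $b_0\in\CC$ represent a point of $O$. By Lemma \ref{lem:coordinates}(2),
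$P_{s,0}(b_0)=P'_{s,0}(b'_s)$ with $b'_s$ bounded. Restrict $s$ to a sequence
along which $b'_s\to b'_0$, and choose $6g-6$ curves whose $\Psi'_\gamma$ are
coordinates near $b'_0$. For these curves, write \eqref{eqn:limit} as
$G_{s,t}\to\Psi$ and $G'_{s,t}\to\Psi'$. Since $\Psi(b_0)=\Psi'(b'_0)$, on a
fixed neighborhood of $b_0$ we can define
$$K_{s,t}=(G'_{s,t})^{-1}\circ G_{s,t},\qquad K=(\Psi')^{-1}\circ\Psi,$$
and $K_{s,t}\to K$ uniformly for $|\Re t|\leq1$. The identity
\begin{equation}\label{eqn:transition}
P'_{s,t}\circ K_{s,t}=P_{s,t}
\end{equation}
holds for real $(b,t)$ near $(b_0,0)$, and so it holds throughout. In the
limit, $\Psi'_\gamma\circ K=\Psi_\gamma$ for every curve $\gamma$. Hence $K$
is a local biholomorphism, by Lemma \ref{lem:coordinates}(1).

Let $D$ be a small ball about $b_0$ in $\rho^{-1}(V)$, with a coordinate
$z\in\C^m$ that is real on real points. Fix a large $s_0$ and put
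$V'=(P'_{s_0,0})^{-1}(V)$. Theorem \ref{thm:linear}, used in the two systems
in turn, gives $P_{s,t}(D)\subset V$ and $K_{s,t}(D)\subset V'$. (These
inclusions hold for real $z$ and $t$, and then by analytic continuation.) So
$K(D)\subset V'$. Move $b_0$ slightly in $O$ so that $K(b_0)$ is a smooth
point of $V'$. On a smaller ball we can then write
$$K^{-1}K_{s,t}(z)=z+\eta_s(z,t),$$
where $\eta_s$ is holomorphic, is periodic in $t$, and tends to zero
uniformly.

\smallskip\noindent\emph{Step 2: an entire curve.}
We work with series $\sum u_ne^{nt}$ under the Banach algebra norm
$\sum|u_n|e^{|n|/2}$. Let $\mathrm{pr}$ be the projection to the terms with
$n<0$. By the Cauchy estimates, for large $s$ the map
$u\mapsto-\mathrm{pr}\,\eta_s(z+u,\cdot)$ is a contraction of a small ball.
Its fixed point $u^+$ depends holomorphically on $z$, has real coefficients
when $z$ is real, and tends to zero as $s\to\infty$. The series
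$u^-=u^++\eta_s(z+u^+,\cdot)$ has only terms with $n\geq0$. Thus $u^+$ is
small on $\Re t>-\frac12$ and $u^-$ is small on $\Re t<\frac12$. By
\eqref{eqn:transition}, the formulas
$$h(t)=\begin{cases}
P_{s,t}(z+u^+(t)),&\Re t>-\frac12,\\
P'_{s,t}K(z+u^-(t)),&\Re t<\frac12
\end{cases}$$
define a holomorphic map $h:\C\to V$. Take $z$ real, so that
$h(\R)\subset\T(S)$. Theorem \ref{thm:shear}(1) and \eqref{eqn:growth} give
\begin{equation}\label{eqn:type}
2\log|\tr_\gamma h(t)|\leq|\Re t|\,i(\gamma,F_\delta)+O_\gamma(1),
\end{equation}
and the reverse inequality also holds when $t$ is real.

\smallskip\noindent\emph{Step 3: the curve is a twist orbit.}
By \eqref{eqn:type} and Liouville's theorem, every curve disjoint from
$F_\delta$ has constant trace along $h$. So for real $t$ the surface $h(t)$
is obtained from $h(0)$ by twisting a distance $\tau_i(t)$ along each
$\delta_i$.

Choose a curve that crosses $\delta_i$ once or twice and misses the other
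components. Its trace is $c_1\zeta+c_0+c_{-1}\zeta^{-1}$, where
$c_1c_{-1}\neq0$ and $\zeta$ is $e^{\tau_i/2}$ or $e^{\tau_i}$. The trace of
its image under the Dehn twist is the same expression with $\zeta$ multiplied
by a positive constant other than $1$. So $\zeta$ and $\zeta^{-1}$ are affine
combinations of two traces, and they extend to entire functions of
exponential type. It follows that $\tau_i(t)=\sigma_it$ for a constant
$\sigma_i$. By \eqref{eqn:type} and its reverse, $|\sigma_i|=d_i$.

To compare the signs, differentiate $\ell_\lambda\circ h$ at $t=0$. The
function $\ell_\lambda$ is linear in the first coordinate system and
$u^+\to0$, so the derivative is $\sum d_i\,i(\lambda,\delta_i)+o(1)$ as
$s\to\infty$. By \eqref{eqn:reciprocity} the derivative also equals
$-\sum\sigma_i\,e_\lambda\ell_{\delta_i}$. Now $e_\lambda=\pm jy$, and by
\eqref{eqn:limit} the derivative of $\ell_{\delta_i}$ along $jy$ tends to
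$2a_{\delta_i}(y)$. This is $i(\delta_i,\lambda)>0$, by the linearity on
$[\nu,y]$ noted above. So for large $s$ all the $\sigma_i$ have the same
sign, and $h'(0)=\pm e_{F_\delta}$.

Fix such an $s$. By Theorem \ref{thm:linear}, $D$ is locally invariant under
$jW$, so $h(t)\in P_{s,0}(D)$ for small $t$. As $z$ varies, $h(0)$ fills an
open set of real points of $P_{s,0}(D)$. Consider the condition that
$e_{F_\delta}$ be tangent to $P_{r,0}(D)$ at $P_{r,0}(z)$. It is real
analytic in $(z,r)$ for $r\geq0$. Because $D$ is locally invariant under
$j\nu$, it holds on an open set. Hence it holds for $r=0$. We have proved
tangency on a dense subset of $O$, which suffices.
\end{proof}

\begin{remark}
This argument was suggested by the Riemann--Hilbert problems and the
Kontsevich--Soibelman wall-crossing formula in \cite{GMN}, although we use no
results from that theory.
\end{remark}

\section{Blocks}

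A multicurve $\alpha=\sum h_i\alpha_i$ is a \emph{block} if $e_\alpha$ is
tangent and there are positive rationals $r_i$ such that the functions
$\ell_{\alpha_i}/r_i$ all agree on $O$. A multicurve is \emph{good} if its
components can be partitioned into blocks.

A rational ratio between two lengths is a polynomial relation between the
traces. So if it holds on an open subset of $O$, it holds on all of
$V\cap\T(S)$. Following an earthquake path to infinity, we see that for a
block
\begin{equation}\label{eqn:ratio}
i(\lambda,\alpha_i)/r_i\ \text{ is independent of $i$ whenever $e_\lambda$
is tangent.}
\end{equation}
For sufficiently divisible $n$, consider the product of the Dehn twists about
the $\alpha_i$ with exponents $nh_i/r_i$. It moves each point of $O$ along an
orbit of $e_\alpha$, so it belongs to $\Gamma_V$. We call it a \emph{block
twist}.

\begin{lem}\label{lem:blocks}
Let $\alpha$ be the horizontal multicurve of a rational differential. Suppose
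that $e_\mu$ is tangent for the foliation $\mu$ in every rational direction
near the horizontal. Then $\alpha$ is good.
\end{lem}

\begin{proof}
Write $\alpha=\sum h_i\alpha_i$, let $\beta$ be the vertical multicurve, and
put $c_i=i(\beta,\alpha_i)$. For large divisible $t$, the multitwist with
exponents $\pm th_i/c_i$ is affine. It takes $\beta$ to the multicurve
$\beta_t$ in a rational direction near the horizontal. For one choice of
sign, and for any $r\in\R$,
$$f_t(X):=\ell_{\beta_t}(E_{-rt\alpha}X)=\ell_\beta(E_{t\sum u_i\alpha_i}X),
\qquad u_i=h_i\Bigl(\frac{\ell_{\alpha_i}(X)}{c_i}-r\Bigr).$$
Since $e_\alpha$ and $e_{\beta_t}$ are tangent and earthquakes are
symplectic, the Hamiltonian field of $f_t$ is tangent.

As $t\to\infty$, the function $f_t/t$ converges to
$\sum h_i|\ell_{\alpha_i}-rc_i|$. It is convex in the shear coordinates of a
maximal lamination containing $\alpha$, so its differential converges
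wherever the limit is differentiable. Therefore
$\sum h_i\operatorname{sign}(\ell_{\alpha_i}-rc_i)e_{\alpha_i}$ is tangent to
$O$ at each point where none of the signs is zero.

Partition the indices according to the function $\ell_{\alpha_i}/c_i$ on $O$.
On a dense subset of $O$, distinct parts give distinct values. Varying $r$ at
these points shows that each part is a block.
\end{proof}

\begin{lem}\label{lem:circle}
If $\alpha$ and $\beta$ are good and fill, then every rational direction on
$q(\beta,\alpha)$ gives a good multicurve.
\end{lem}

\begin{proof}
By \eqref{eqn:ratio}, the moduli of the cylinders in a block are proportional
to the exponents of its block twist. So for some integer $t>0$, the group
$\Gamma_V$ contains affine maps with derivatives
$\left(\begin{smallmatrix}1&t\\0&1\end{smallmatrix}\right)$ and
$\left(\begin{smallmatrix}1&0\\t&1\end{smallmatrix}\right)$. Their product
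has trace $2+t^2$. It is a reciprocal pseudo-Anosov map with irrational
eigendirections, and for it $W=\Pi$. Apply Theorem \ref{thm:twist} and then
Lemma \ref{lem:blocks}.
\end{proof}

Let $\Lambda\subset\ML(S)\setminus\{0\}$ be the closure of the set of good
multicurves, and let
$$M=\{q(\mu,\lambda)\mid\mu,\lambda\in\Lambda\text{ fill}\}.$$
Both sets are $\Gamma_V$-invariant, and $e_\lambda$ is tangent for every
$\lambda\in\Lambda$. The set $M$ is closed among nonzero differentials and
its rational points are dense. By Lemma \ref{lem:circle} it is
$\GL_2^+\R$-invariant.

\begin{lem}\label{lem:start}
The set $M$ contains a neighborhood in $W+iW$ of the differential of
$\varphi$. Every multicurve in $\Lambda$ is good, and uniquely ergodic
foliations are dense in $\Lambda$.
\end{lem}

\begin{proof}
By Theorem \ref{thm:twist} and Lemma \ref{lem:blocks}, the rational points of
$W+iW$ near $(1+i)(x+iy)$ have two good foliations. This gives the first
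statement. In particular, $\Lambda$ contains the uniquely ergodic foliations
$F_x$ and $F_y$. Every $\lambda\in\Lambda$ fills with one of them, and hence
with a nearby good multicurve $\beta$. All directions on $q(\beta,\lambda)$
give elements of $\Lambda$. The remaining statements now follow from Lemma
\ref{lem:blocks} and \cite{KMS}.
\end{proof}

\begin{remark}
Lemma \ref{lem:blocks} is a hyperbolic counterpart of Wright's cylinder
deformation theorem \cite{WrightCyl}. We cannot quote that theorem, because
$M$ is not yet known to have closed image in moduli space.
\end{remark}

\section{Leaves}

\begin{lem}\label{lem:leaf}
The intersection of $M$ with a stratum is given locally, in period
coordinates, by $P+iP$ for a real subspace $P\subset H$.
\end{lem}

\begin{proof}
Near $x+iy$ the intersection is a product $U+iU'$, where $U$ and $U'$ consist
of the $w$ near $x$ and near $y$ with $F_w\in\Lambda$. Shrink these sets
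until their linear spans $P$ and $P'$ stop decreasing. Invariance under
$\GL_2^+\R$ allows us to add small multiples of elements of $U'$ to elements
of $U$. So $U$ contains a neighborhood of $x$ in $x+P'$, and $P'\subset P$.
The same holds with the roles exchanged.
\end{proof}

We call the components of these intersections \emph{leaves}. A point of $M$
is \emph{regular} if it has a neighborhood in $M$ that lies in one stratum.
The number of distinct zeros is bounded and lower semicontinuous, so regular
points are open and dense. At a regular point $P$ is rational, since rational
points are dense. Also, $w\mapsto F_w$ is a homeomorphism from a neighborhood
of $x$ in $P$ to a neighborhood of $F_x$ in $\Lambda$.

Fix a good multicurve $\alpha=\sum h_i\alpha_i$ with the largest possible
number $\kappa$ of components, and partition it into $d$ blocks. Each block
gives vectors $(h_i)$ and $(r_i)$ in $\R^\kappa$, supported on its indices.
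Let $\cA$ be the span of the vectors of the first kind and $\cR$ the span of
those of the second. Both spaces have dimension $d$, and the dot product
pairs them perfectly. By \eqref{eqn:ratio},
$$c(\lambda):=\bigl(i(\lambda,\alpha_i)\bigr)_i\in\cR
\qquad(\lambda\in\Lambda).$$

If $\beta$ fills with $\alpha$ and $u\in\R^\kappa$, let $\beta^u$ be the
foliation obtained by cutting along each $\alpha_i$ and regluing with a shift
of transverse measure $u_i$. This is a translation in Dehn--Thurston
coordinates. A product of block twists sends $\beta\in\Lambda$ to $\beta^u$
for some $u\in\cA$. When the $\alpha_i$ are cores of cylinders, oriented so
that $x(\alpha_i)>0$, we have $F_x^u=F_{x+u^*}$ for small $u$. Here
$u^*=\sum u_i\alpha_i^*$, where $\alpha_i^*\in H$ is the integral class dual
to $\alpha_i$. With a sign independent of $i$,
\begin{equation}\label{eqn:dual}
\omega(\alpha_i^*,w)=\pm2w(\alpha_i).
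\end{equation}

The next lemma is a standard fact about large twisting; compare \cite{Rafi}.

\begin{lem}\label{lem:cylinder}
Let $\beta$ and $\beta'$ be multicurves that each fill with $\alpha$. Let
$\tau$ be a multitwist with a nonzero exponent $n_i$ on each $\alpha_i$. For
large $n$, the pair $\beta,\tau^n\beta'$ fills and each $\alpha_i$ is the
core of a cylinder on $q(\beta,\tau^n\beta')$. The slopes of two of these
cylinders have the same sign exactly when the exponents do.
\end{lem}

\begin{proof}
In the annular cover of $\alpha_i$, lifts of $\beta$ and $\tau^n\beta'$ that
cross the core meet $n|n_i|+O(1)$ times. So no curve that crosses $\alpha$
misses both multicurves, while every other curve meets $\beta$. By the
Gauss--Bonnet theorem, all but boundedly many of these intersections occur in
a flat cylinder about $\alpha_i$. In this cylinder, the sign of the slope
determines the direction in which the horizontal leaves wind relative to the
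vertical ones.
\end{proof}

\begin{lem}\label{lem:rigid}
\begin{enumerate}
\item A good multicurve supported on $\alpha$ has its weight vector in $\cA$.
\item If $\beta\in\Lambda$ fills with $\alpha$ and $u\in\cA$, then
$\beta^u\in\Lambda$.
\item If $\beta$ and $\beta'$ are good, each fills with $\alpha$, and
$c(\beta)=c(\beta')$, then $\beta'=\beta^u$ for some $u\in\cA$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Consider the space of $u$ for which $\sum u_ie_{\alpha_i}$ is tangent. It
contains $\cA$. The functions $\sum u_i\ell_{\alpha_i}$ on $O$ form a space
of dimension at most $d$. Suppose that $\sum u_i\ell_{\alpha_i}$ vanishes on
$O$ for such a $u$, and let $\beta$ be good and fill with $\alpha$. Since
$e_\beta$ is tangent, \eqref{eqn:reciprocity} shows that $\ell_\beta$ is
constant along the orbits of $\sum u_ie_{\alpha_i}$ through $O$. This forces
$u=0$. So the space has dimension at most $d$, and it equals $\cA$.

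(2) If $\beta$ is good and $u\in\cA$ is positive and rational, then
$\beta^{\pm u}$ are rational directions on $q(\beta,\sum u_i\alpha_i)$. They
are good by Lemma \ref{lem:circle}. Compose two such shifts and take limits.

(3) Let $\tau$ be a product of positive block twists, one for each block. By
Lemma \ref{lem:cylinder}, the $\alpha_i$ are cores of cylinders on
$q(\beta,\tau^n\beta')$. Since $c(\beta)=c(\beta')$, their slopes are all $1$
or all $-1$. The multicurve in this direction is good and contains every
$\alpha_i$. By maximality it has no other components, and by (1) its weight
vector $u$ lies in $\cA$. The horizontal and vertical foliations differ by a
shear in this direction, so $\tau^n\beta'=\beta^{\pm u}$. Finally,
$\tau^{-n}$ also acts as a shift by an element of $\cA$.
\end{proof}

Let $\Omega\subset M$ be the set of differentials on which every $\alpha_i$
is the core of a cylinder. It is open, and it is nonempty by Lemma
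\ref{lem:cylinder}. An \emph{$\alpha$-leaf} is a leaf through a regular point
of $\Omega$.

\begin{lem}\label{lem:symplectic}
An $\alpha$-leaf $L$ has complex dimension $2d$, and $\omega$ is
nondegenerate on its tangent space. The block twists of $\alpha$ preserve
$L$.
\end{lem}

\begin{proof}
Work at a regular point of $\Omega\cap L$, rotated so that $F_x$ is uniquely
ergodic. Let $U$ be a small neighborhood of $x$ in $P$, and let $F_U$ be its
image in $\Lambda$. The linear map $c:w\mapsto(w(\alpha_i))_i$ agrees with
$c(F_w)$ on $U$, so it takes $P$ to $\cR$. By Lemma \ref{lem:rigid}(2), its
kernel contains $\cA^*=\{u^*\mid u\in\cA\}$. Applying Lemma
\ref{lem:rigid}(3) to nearby rational points of $U$ shows that the kernel is
exactly $\cA^*$.

To see that $c$ is onto, choose a block. Let $\tau$ be a product of block
twists that is positive on this block and negative on all the others, and let
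$\varepsilon$ be the corresponding diagonal matrix of signs. Take a good
$\beta\in F_U$ and a large $n$. Let $x'+iy'$ be a regular point near
$q(\beta,\tau^n\beta)$, with subspace $P'$. As $w\in P'$ varies near $x'$,
the foliation $F_w$ fills an open subset of $F_U$. So the period vectors
$(w(\alpha_i))_i$ of $P'$ form the space $c(P)$. As $w$ varies near $y'$, the
foliation $\tau^{-n}F_w$ fills an open subset of $F_U$, and by Lemma
\ref{lem:cylinder} the period vector is $\pm\varepsilon c(F_w)$. Hence
$\varepsilon c(P)=c(P)$. All entries of $c(x)$ are positive, so $c(P)$
contains the vector $(r_i)$ of the chosen block. Thus $c(P)=\cR$.

It follows that $\dim P=2d$. By \eqref{eqn:dual}, the subspace $\cA^*$ is
isotropic and pairs perfectly with $P/\cA^*=\cR$, so $\omega$ is
nondegenerate. Shearing or stretching the cylinders of a block changes the
periods by a complex multiple of a vector in $\cA^*$, so these deformations
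stay in $L$. A block twist is one of the shears.
\end{proof}

\section{Algebraicity}

We apply the following results to quadratic differentials by passing to
orientation double covers. Let $p$ be the projection from relative to
absolute cohomology.

\begin{thm}[\cite{EMM,Filip,EFW}]\label{thm:emm}
A closed $\GL_2^+\R$-invariant subset of a stratum over moduli space is a
finite union of affine invariant submanifolds $\cM$. These are locally linear
in period coordinates and are algebraic varieties. The algebraic hull of the
Kontsevich--Zorich cocycle on $p(T\cM)$ is the full stabilizer of $p(\Pi)$ in
the symplectic group.
\end{thm}

\begin{cor}\label{cor:span}
On an open dense subset of $\cM$, the cores of cylinders span the dual of
$p(T\cM)$.
\end{cor}

\begin{proof}
Cylinders persist under small deformations. So the set where the span has
maximal dimension is open and invariant, hence of full measure, and the span
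is locally constant there. Its annihilator is an invariant subbundle. It
meets $p(\Pi)$ trivially, since there are cylinders in more than one
direction. By Theorem \ref{thm:emm}, it is either zero or the symplectic
complement of $p(\Pi)$. The latter is locally constant only when it is zero.
\end{proof}

\begin{thm}\label{thm:closed}
An $\alpha$-leaf $L$ is an irreducible component of the preimage of an affine
invariant submanifold.
\end{thm}

\begin{proof}
We first bound the shapes of blocks. Let $\Delta$ be the determinant of
$\omega$ on the integral points of $P$. It is a positive integer, constant
along $L$. At a rational point of $L$, let $\sum h_i\gamma_i$ be a block of
the horizontal multicurve. Put $c_i=x(\gamma_i)>0$ and $a=\sum h_ic_i$.
Rescaling the block keeps the multicurve good, so $v=\sum h_i\gamma_i^*$ lies
in $P$. By \eqref{eqn:ratio}, the forms $w(\gamma_i)/c_i$ agree on $P$. So by
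\eqref{eqn:dual}, the vector of $P$ dual to the integral form
$w\mapsto w(\gamma_i)$ is $\pm c_iv/2a$, and $\Delta$ times this vector is
integral. Evaluate it on a saddle connection that crosses the $l$th cylinder.
We find that
$$m_{il}=\Delta c_ih_l/2a$$
is a positive integer. Since $m_{il}m_{li}\leq\Delta^2$, each $m_{il}$ is at
most $\Delta^2$. Thus the ratios $c_i/c_l$ and $h_i/h_l$ lie in a finite set
that depends only on $\Delta$. The same holds in every rational direction,
and on every translate of $L$ by a mapping class.

Let $\cM$ be a component of maximal dimension of the closure of the image of
$L$. Choose a smooth point of $\cM$ that lies on no other component and has
cylinders $C_1,\dots,C_r$ whose cores span the dual of $p(T\cM)$. Work in a
small period chart about a lift of this point. The rational points $q$ of
translates of $L$ are dense in $\cM$ there.

Consider such a point $q$, with subspace $P_q$. The cylinders $C_l$ persist
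on $q$. The block containing $C_l$ gives a vector $v_l\in P_q$ that is dual,
up to scale, to the core of $C_l$. Since $P_q$ is symplectic, $p$ is
injective on it. So the cores span its dual, and the $v_l$ span $P_q$. By the
first paragraph, all cylinders in these blocks have bounded circumference.
Their cores therefore lie in finitely many classes, and the ratios of the
weights are also finite in number. So there are finitely many possibilities
for the lines $\R v_l$, and hence for $P_q$.

As $q\in P_q+iP_q$, density gives $\dim\cM=2d$. Thus an open subset of $L$
maps to an open subset of $\cM$, and the theorem follows by analytic
continuation.
\end{proof}

\section{Totally geodesic subvarieties}

Let $L$ be an $\alpha$-leaf, let $\overline L\subset M$ be its closure, and
let $N$ be the projection of $\overline L$ to $\T(S)$. By Theorems
\ref{thm:emm} and \ref{thm:closed}, $\overline L$ is an irreducible component
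of the preimage of an algebraic variety. The projection is proper after
projectivizing, so $N$ is a subvariety of $\T(S)$.

\begin{lem}\label{lem:dimension}
We have $\dim_\C N\leq d$.
\end{lem}

\begin{proof}
The translates of $\overline L$ form a locally finite family. Its translates
by $\Stab(N)$ all meet the compact set of unit differentials on a fixed
$X\in N$. So $\Stab(\overline L)$ has finite index in $\Stab(N)$.

Let $\beta$ be a multicurve that fills with $\alpha$ and is a foliation of a
point of $L$. If $\psi\in\Stab(\overline L)$ fixes each $\alpha_i$, then
$\psi\beta$ is good, and Lemma \ref{lem:rigid}(3) gives $\psi\beta=\beta^u$
with $u\in\cA$. In particular, $\psi$ preserves the filling system of arcs
that $\beta$ cuts on $S\setminus\alpha$. We draw two conclusions.
\begin{itemize}
\item[(a)] The elements of $\Stab(N)$ that fix each $\alpha_i$ have finite
image in the mapping class group of $S\setminus\alpha$.
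\item[(b)] If a multitwist about some of the $\alpha_i$ preserves $N$, then
its support is a union of blocks.
\end{itemize}

Adjoin to $\T(S)$ the noded surfaces in which some of the $\alpha_i$ are
pinched, and divide by the group $\Z^\kappa$ of multitwists. The result $\cD$
is a complex manifold, and its map to the Deligne--Mumford compactification
is locally a quotient by a finite group \cite{HK}. The curve $\alpha_i$ is
pinched along a divisor $\{t_i=0\}$. These divisors cross normally and meet
in $\T(S\setminus\alpha)$.

Take the closure of the image of $N$ in the compactification, pull it back to
$\cD$, and normalize. Let $\widehat N$ be the connected component determined
by $N$. It has points over $\T(S\setminus\alpha)$, since we can stretch all
the blocks within $L$. Let $B$ be an irreducible component of the set of
these points.

Consider a prime divisor of $\widehat N$ on which some $t_i$ vanishes. The
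monodromy about it is the multitwist whose exponents are the orders of
vanishing of the $t_i$, and this multitwist preserves $N$. By (b), the $t_i$
in one block have the same zero set on $\widehat N$. So $B$ is locally a
component of the zero set of $d$ functions, and $\dim B\geq\dim N-d$.

On the other hand, the quotient of $B$ by its stabilizer in
$\Stab(\alpha)/\Z^\kappa$ is quasi-projective. Indeed, it is finite over a
piece of the boundary in the normalization of a projective variety. This
stabilizer preserves $\widehat N$, so its elements are represented in
$\Stab(N)$, and it is finite by (a). Hence bounded holomorphic functions on
$B$ are constant. But $B$ maps with finite fibers to $\T(S\setminus\alpha)$,
which is a bounded domain. So $\dim B=0$.
\end{proof}

\begin{thm}\label{thm:geodesic}
The subvariety $N$ is smooth and totally geodesic of dimension $d$, and
$QN=\overline L=M$.
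\end{thm}

\begin{proof}
For $X\in N$, let $C_X$ be the fiber of $\overline L$ over $X$, together with
zero. It is an algebraic cone whose components have dimension at least
$2d-\dim N\geq d$. Since $\overline L$ is $\GL_2^+\R$-invariant, the
Teichm\"uller exponential map embeds $C_X$ as a closed subset of $N$. So
$C_X$ and $N$ both have dimension $d$. The mod $2$ fundamental class of $C_X$
maps to a nonzero class in the top Borel--Moore homology of $N$. As $N$ is
irreducible, this is the fundamental class of $N$, and the embedding is onto.
Thus $N$ is totally geodesic and $QN=\overline L$.

The limits at $X$ of secant lines of $N$ are tangent to the disks generated
by $C_X$, so they form a cone of real dimension $2d$. This cone is algebraic
\cite{Whitney}. Hence some linear projection to $\C^d$ is injective on $N$
near $X$, and $N$ is smooth.

Let $\Lambda_L\subset\Lambda$ be the closure of the set of foliations of
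points of $L$. Two nonproportional uniquely ergodic elements of $\Lambda_L$
are limits of points of $N$ in Thurston's compactification \cite{KMS,Masur}.
The segments joining these points accumulate on the geodesic defined by the
two foliations \cite{Klarreich}, so this geodesic lies in $N$. By \cite{KMS},
it follows that $\overline L$ contains every point of $M$ whose foliations
are interior points of $\Lambda_L$ in $\Lambda$. It remains to show that
$\Lambda_L=\Lambda$.

Since $L$ has a regular point, $\Lambda_L$ contains a nonempty open subset
$U$ of $\Lambda$. Let $U'$ be any other. Choose good multicurves $\beta\in U$
and $\beta'\in U'$ that fill with $\alpha$, and let $\tau$ be a product of
positive block twists. For large $n$ we have $q(\beta,\tau^n\beta')\in\Omega$.
Let $L'$ be the $\alpha$-leaf through a nearby regular point. Then
$\Lambda_L\cap\Lambda_{L'}$ has interior. By the previous paragraph,
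$\overline L$ and $\overline{L'}$ share a nonempty open subset of $M$, and so
they are equal by irreducibility. Hence $\Lambda_L$ meets $\tau^nU'$. As
$\tau L=L$, it also meets $U'$. Therefore $\Lambda_L=\Lambda$.
\end{proof}

\begin{remark}
The dimension count in the first paragraph is the one used by McMullen,
Mukamel, and Wright \cite{MMW}. Lemma \ref{lem:dimension} may be compared
with \cite{AW,BDR}, which describe the boundary of a subvariety already known
to be totally geodesic.
\end{remark}

\section{Density}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $N$ as in Theorem \ref{thm:geodesic}. Since $QN=M$, it is
$\Gamma_V$-invariant and satisfies (1) and (3). It contains the axis of
$\varphi$ by Lemma \ref{lem:start}. For $X\in O$, the map
$\lambda\mapsto E_\lambda X$ embeds $\Lambda$ in $V\cap\T(S)$, which has real
dimension $m$. As $\Lambda$ contains a ball of dimension $2d$, we obtain (2).
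\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
Powers of $\varphi$ are reciprocal, so we may assume that $\varphi$ preserves
our copy of $\T(S)$. Let $V$ be an irreducible component of the Zariski
closure of an orbit. A power of $\varphi$ lies in $\Gamma_V$. The subvariety
$N$ of Theorem \ref{thm:main} contains the axis, so it is $\T(S)$. Hence
$\dim V\geq6g-6$.
\end{proof}

Bell \cite{Bell} proved that the times at which an orbit of an automorphism
of an affine variety visits a subvariety form a finite set together with
finitely many full arithmetic progressions. Theorem \ref{thm:orbit}, applied
to the powers of $\varphi$, rules out the progressions.

\begin{cor}
For $\varphi$ as in Theorem \ref{thm:orbit} and any $X\in\T(S)$, a nonzero
regular function on $\X_\C(S)$ vanishes at only finitely many of the points
$\varphi^nX$.
\end{cor}

\begin{proof}[Proof of Theorem \ref{thm:family}]
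The smooth locus of $Z$ is a connected real analytic manifold, so the Zariski
closure $V$ of $Z$ is irreducible. The group $\Gamma_V$ contains a finite
index subgroup of $\Stab(Z)$. By Theorem \ref{thm:main}, it suffices to find
a reciprocal pseudo-Anosov map in this subgroup.

The image of $Z$ contains a noncompact closed algebraic curve. A power of the
monodromy about a puncture of this curve is a positive multitwist $\tau_1$.
The monodromy group of a nonconstant family is irreducible \cite{McMullen},
and an infinite irreducible group contains a pseudo-Anosov map \cite{Ivanov}.
Conjugating $\tau_1$ by a high power of this map gives a positive multitwist
$\tau_2$ whose support fills with that of $\tau_1$. After taking powers, both
lie in our subgroup.

Thurston's construction \cite{ThurstonBull} gives a flat surface on which
$\tau_1$ and $\tau_2^{-1}$ are affine, with derivatives
$\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
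$\left(\begin{smallmatrix}1&0\\\xi&1\end{smallmatrix}\right)$ for an
algebraic number $\xi>0$. For $n>0$ the map $\tau_1^n\tau_2^{-1}$ is
pseudo-Anosov, and $k$ and $1/k$ are the roots of $t^2-(2+n\xi)t+1$. By
Hilbert's irreducibility theorem, this polynomial is irreducible over
$\Q(\xi)$ for infinitely many $n>0$. For such $n$ the map is reciprocal.
\end{proof}

When $Z$ is itself a Teichm\"uller disk, the exceptions can be described
without reference to the monodromy.

\begin{cor}
Let $Z$ be a Teichm\"uller disk that covers a non-arithmetic Teichm\"uller
curve. Then $Z$ is Zariski dense in $\X_\C(S)$, unless the curve lies in one
of the finitely many proper totally geodesic subvarieties of $\cM_g$ of
dimension at least two. If $g=2$ and $Z$ is generated by an abelian
differential with a double zero, then $Z$ is always Zariski dense.
\end{cor}

\begin{proof}
Teichm\"uller curves are not compact, so the preceding proof gives a
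reciprocal $\varphi$ whose axis lies in $Z$. Thus $Z\subset N$. By Theorem
\ref{thm:main}(3) we have $N\neq Z$, and the first statement follows from
\cite{Wright}.

In the second case $\dim H=4$. The plane $\Pi$ is not rational, and the
dimension of $W$ is the degree of $k$, which is even. So $W=H$. By Lemma
\ref{lem:start}, $QN$ contains an open subset of the stratum. Every surface
of genus two carries an abelian differential with a double zero, so this open
set projects to a set with interior in $\T(S)$. Hence $N=\T(S)$.
\end{proof}

\end{document}
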